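\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[text={6in,8.5in},centering]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\p{\partial}
\def\eps{\varepsilon}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cE{\mathcal E}
\def\cU{\mathcal U}
\def\cO{\mathcal O}
\def\fp{\mathfrak p}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Reaction-diffusion equations and the flux at one point]{Determining a reaction-diffusion equation from the flux at one point and one instant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the equation $\p_tu-\Delta u+a(t,x,u)=0$ in dimension $n\geq2$, with Dirichlet data supported in an arbitrary open piece $\Gamma$ of the boundary. Each experiment returns one number, the flux at a fixed boundary point at the final time. We prove that these numbers determine a smooth reaction term, including its linear part, at every state that the solutions can reach, provided that for a dense set of times $a$ is not linear in $u$ to infinite order at $\Gamma$. No analyticity is assumed. The proviso can be dropped if $a$ is analytic in $u$ and its linear part is known, whereas a linear reaction term is never determined. The nonlinearity acts as a detector: the Hessian of the measurement determines the local Dirichlet-to-Neumann map of the linearized equation. We recover the potential from this map by a Carleman estimate for a mixed heat kernel.
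\end{abstract}
\maketitle

\section{Introduction}
Throughout the paper $\Omega\subset\R^n$, $n\geq2$, is a smooth bounded connected open set, $T>0$, $M=(0,T)\times\Omega$ and $\Sigma=(0,T)\times\p\Omega$. All coefficients are real. By a reaction term we mean a function $a(t,x,\mu)$ on $\overline M\times\R$ with $a(t,x,0)=0$ and with one of the following kinds of regularity.
\begin{itemize}
\item[{\bf(S)}] $a\in C^\infty(\overline M\times\R)$.
\item[{\bf(A)}] The map $\mu\mapsto a(\cdot,\cdot,\mu)$ is real analytic from $\R$ to $C^{\alpha/2,\alpha}(\overline M)$, for some $\alpha\in(0,1)$.
\end{itemize}
The corresponding reaction-diffusion model is
\begin{equation}\label{semi}
\begin{cases}
\p_tu-\Delta u+a(t,x,u)=0&\text{on }M,\\
u=f&\text{on }\Sigma,\\
u|_{t=0}=0&\text{on }\Omega.
\end{cases}
\end{equation}
Fix a nonempty open set $\Gamma\subset\p\Omega$ and a point $p\in\p\Omega$, which need not lie in $\Gamma$. Write $\Gamma_T=(0,T)\times\Gamma$. For an open interval $I\ni0$, let $\mathcal K_I$ be the set of $f\in C_0^\infty(\Gamma_T)$ with values in $I$. We call $I$ \emph{admissible} if \eqref{semi} has a classical solution $u^f$ on $\overline M$ for each $f\in\mathcal K_I$. By the maximum principle all short intervals are admissible, and so is $I=\R$ when $\mu a\geq-C\mu^2$. Our measurement is the scalar functional
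$$\cM_a(f)=\p_\nu u^f(T,p),\qquad f\in\mathcal K_I,$$
where $\nu$ is the outer unit normal. It does not change when $a$ is modified outside the reachable set
$$\mathcal R_a=\{(t,x,u^f(t,x))\,:\,(t,x)\in M,\ f\in\mathcal K_I\}.$$
The natural question is therefore the following.
\begin{itemize}
\item[{\bf(IP)}] Does $\cM_a$ determine $a$ on $\mathcal R_a$?
\end{itemize}

The recovery of $a$ from boundary data goes back to Isakov \cite{Is}; see \cite{KiU} for data on the whole lateral boundary and \cite{ChK,KLL} for data on suitable parts of it. The work closest to ours is that of Feizmohammadi, Kian and Uhlmann \cite[Theorem 1.1]{FKU}, where $\Gamma$ is arbitrary. They determine $a$ from the flux on all of $\Gamma_T$, assuming (A) and that the linear part $\p_\mu a(t,x,0)$ is zero. For the elliptic equation $\Delta u+q(x)u^m=0$, $m\geq2$, Salo and Tzou \cite{ST} showed that the flux at one point suffices; there too the linearized equation is known. A single point problem for a biharmonic equation is studied in \cite{FLLZ}.

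Our main result needs neither analyticity nor any knowledge of the linear part. In their place we ask that the equation be nonlinear somewhere on $\Gamma$, in the following weak sense.
\begin{itemize}
\item[{\bf(N)}] For each $t$ in a dense subset of $(0,T)$ there are $x\in\Gamma$, $\mu\in I$ and a multi-index $\alpha$ such that $\p_x^\alpha\p_\mu^2a(t,x,\mu)\neq0$.
\end{itemize}
For instance, (N) holds for the Fisher and Allen--Cahn type terms $q(t,x)\mu+c(t,x)\mu^k$, $k=2,3$, as soon as $c(t,\cdot)\not\equiv0$ on $\Gamma$ for each $t$.

\begin{theorem}\label{thm_main}
Let $a_1,a_2$ be reaction terms satisfying {\rm(S)}, let $I$ be admissible for both, and let $a_1$ satisfy {\rm(N)}. Then
$$\cM_{a_1}=\cM_{a_2}\implies\mathcal R_{a_1}=\mathcal R_{a_2}\ \text{ and }\ a_1=a_2\text{ on }\mathcal R_{a_1}.$$
\end{theorem}

By the strong maximum principle, the fibre of $\mathcal R_{a_1}$ over each point of $M$ is an open interval containing $0$. Hence $a_1=a_2$ everywhere if both are also analytic in $\mu$. The same is true if $I=\R$ and $|a_1|\leq C|\mu|$, because comparison with the heat equation then gives $\mathcal R_{a_1}=M\times\R$.

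In the class (A), with known linear part, condition (N) is unnecessary. The next theorem contains \cite[Theorem 1.1]{FKU}.

\begin{theorem}\label{thm_an}
Let $a_1,a_2$ be reaction terms satisfying {\rm(A)}, with $\p_\mu a_1(\cdot,\cdot,0)=\p_\mu a_2(\cdot,\cdot,0)$. If for each $f\in C_0^\infty(\Gamma_T)$ we have $\cM_{a_1}(\eps f)=\cM_{a_2}(\eps f)$ for all small $\eps$, then $a_1=a_2$.
\end{theorem}

When the linear part is unknown, some nonlinearity is indispensable.

\begin{proposition}\label{prop_non}
Let $a$ be a reaction term that satisfies {\rm(S)} and is linear in $\mu$ for $t\geq t_1$, where $0\leq t_1<T$. Then there is a nonzero $\tilde q\in C_0^\infty((t_1,T)\times\Omega)$ such that $\cM_{a+\tilde q\mu}=\cM_a$.
\end{proposition}

A reaction term that is real analytic near $\overline M\times\R$ is either linear in $\mu$ or satisfies (N). For such terms the answer to (IP) is thus complete: \emph{$\cM_a$ determines $a$ on $\mathcal R_a$, among all smooth reaction terms, if and only if $a$ is not linear in $\mu$.} For general smooth terms, we do not know whether (N) can be replaced by nonlinearity at interior points only.

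The proof of Theorem~\ref{thm_main} passes through a linear problem. Put $\cL_q=\p_t-\Delta+q$, and let $w_q^h$ be the solution of
\begin{equation}\label{lin}
\cL_qw=0\text{ on }M,\qquad w=h\text{ on }\Sigma,\qquad w|_{t=0}=0.
\end{equation}
The local Dirichlet-to-Neumann map is $\Lambda_q^\Gamma h=\p_\nu w_q^h|_{\Gamma_T}$, for $h\in C_0^\infty(\Gamma_T)$.

\begin{theorem}\label{thm_lin}
If $q_1,q_2\in C^\infty(\overline M)$ and $\Lambda^\Gamma_{q_1}=\Lambda^\Gamma_{q_2}$, then $q_1=q_2$.
\end{theorem}

This is the smooth case of problem (IP2) of \cite{FKU}, where a version linearized at $q=0$ is solved. See \cite{CK} for time-independent potentials and \cite{ChK,KLL,ZDJ} for results under geometric conditions. For us Theorem~\ref{thm_lin} is a tool, and we prove it in full because we have no published proof to quote.

Let us explain how one number can replace a flux profile. The Hessian of $\cM_a$ at $f$ is the form $h\mapsto\int_MV|w_q^h|^2$, where $q=\p_\mu a(t,x,u^f)$ and $V$ is a positive multiple of $\p_\mu^2a(t,x,u^f)$. Both $V$ and $q$ are unknown. They can nevertheless be separated on $\Gamma_T$, by comparing inputs that oscillate in space with inputs that oscillate in time. This gives the Taylor series of $q$ at the boundary, and its dependence on $f$ reveals the local Dirichlet-to-Neumann map. Theorem~\ref{thm_an} has a different and much shorter proof. It rests on the observation that $w(t,x)w'(t,y)$ solves a heat equation in $2n$ space variables when $w$ and $w'$ are both forward solutions.

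Several ingredients come from earlier work. Linearization at a nonzero solution is due to \cite{Is}, higher order linearization to \cite{KLU}, and boundary determination by oscillating data goes back to \cite{KV}. The point measurement is represented by an integrable adjoint solution, as in \cite{ST}. The elliptic analogue of Theorem~\ref{thm_lin} was obtained in the recent solution of the local Calder\'on problem \cite{OAI,CFKU,FK}. Our proof shares with \cite{OAI,CFKU} the use of a mixed kernel and of log-concave scales that shrink to zero, and with \cite{CFKU} the use of a direction tangent to the level sets of the weight. In the parabolic setting, null controllability produces the mixed kernel globally, and the difficulty is its possible growth like $e^{C/(t-s)}$. We exclude this growth by a Carleman estimate for a pair of operators, whose weight contains the Gaussian used in strong unique continuation \cite{Po,Es}.

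\subsection{Organization of the paper}
Section~\ref{sec_prelim} collects facts about the linear equation. Section~\ref{sec_local} contains a local form of Theorem~\ref{thm_lin}, which is made global in Section~\ref{sec_global}. Theorem~\ref{thm_main} and Proposition~\ref{prop_non} are proved in Section~\ref{sec_main}. Section~\ref{sec_prod}, which depends only on Section~\ref{sec_prelim}, gives the proof of Theorem~\ref{thm_an}.

\section{Preliminaries}\label{sec_prelim}
We use the parabolic maximum principles and the $L^r$ and Schauder estimates without comment; see \cite{Li}. We write $\cL_q^*=-\p_t-\Delta+q$, and $U(t,s)$ for the evolution operator of $\cL_q$ with zero Dirichlet condition. Two further known results are needed.
\begin{itemize}
\item[{\bf(UC)}] \cite{SS} Let $J$ be an open interval, $D\subset\R^d$ a connected open set and $E\subset D$ a nonempty open set. Suppose that $w,\p_tw,\nabla^2w\in L^2_{\rm loc}(J\times D)$ and $|\pm\p_tw-\Delta w|\leq C|w|$ for one choice of sign. If $w=0$ on $J\times E$, then $w=0$.
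\item[{\bf(NC)}] \cite{FI,FZ} Let in addition $D$ be smooth and bounded, and $q\in L^\infty((0,T)\times D)$. There is $C$ such that, for $0\leq s<t\leq T$ and $\phi\in L^2(D)$, some $F\in L^2((s,t)\times E)$ satisfies
$$\int_s^tU(t,t')F(t')\,dt'=U(t,s)\phi,\qquad\|F\|\leq Ce^{C/(t-s)}\|\phi\|.$$
\end{itemize}
Here and below $\|\cdot\|$ is an $L^2$ norm.

\begin{lemma}\label{lem_v}
Let $q$ be H\"older continuous on $\overline M$. There is a positive solution $v\in L^1(M)$ of $\cL_q^*v=0$ such that
\begin{equation}\label{rep}
\p_\nu w(T,p)=\int_MFv\,dt\,dx
\end{equation}
whenever $F\in L^\infty(M)$, $\cL_qw=-F$, and $w$ has zero initial and boundary values. If $q$ is smooth, then $v$ is smooth on $(0,T)\times\overline\Omega$, with $v=0$ and $\p_\nu v<0$ on $\Sigma$.
\end{lemma}
\begin{proof}
For $n+2<r<\infty$ the left side of \eqref{rep} is a bounded functional of $F\in L^r(M)$, so it is represented by some $v\in L^{r'}(M)$. By Duhamel's formula, $v(t)$ represents the functional $\phi\mapsto-\p_\nu(U(T,t)\phi)(p)$, which is bounded on $L^2(\Omega)$ for $t<T$. Hence $v(t)=U(t',t)^*v(t')$ for $t<t'<T$, that is, $v$ solves the adjoint Dirichlet problem. By Hopf's lemma each $v(t)$ is nonnegative and nonzero. The remaining claims follow from regularity theory, the strong maximum principle and Hopf's lemma applied to $v$.
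\end{proof}

Near $\p\Omega$ we use boundary normal coordinates $(x',x_n)$, with $x_n>0$ in $\Omega$. A function is \emph{flat} at a point of $\Sigma$ if all its derivatives $\p_{x_n}^k$, $k\geq0$, vanish there. Let $O\subset\Sigma$ be an open set contained in a chart, let $\chi\in C_0^\infty(O)$ be real, and let $0\neq(\sigma,\xi)\in\R\times\R^{n-1}$. For large $\tau$ put
$$\Theta=\tau^2\sigma t+\tau\xi\cdot x',\qquad h_\tau=\chi e^{i\Theta},\qquad Y=\tau x_n,\qquad\omega=(i\sigma+|\xi|_{x'}^2)^{1/2},$$
where $|\xi|_{x'}$ is the length in the boundary metric and $\re\omega>0$. Let $\chi_0(x_n)$ be a cutoff to a thin collar, equal to $1$ near $0$.

\begin{lemma}\label{lem_layer}
Let $q_1,q_2\in C^\infty(\overline M)$ and $w_l=w_{q_l}^{h_\tau}$. There are polynomials $A_{l,k}$ in $Y$, with coefficients in $C_0^\infty(O)$ and $A_{l,0}=\chi$, such that for every $N$
$$w_l=\chi_0\,e^{i\Theta-\omega Y}\sum_{k=0}^N\tau^{-k}A_{l,k}+R_{l,N},\qquad\sup_M(|R_{l,N}|+|\nabla R_{l,N}|)=O(\tau^{1-N}).$$
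If $q_1-q_2=c(t,x')x_n^j+O(x_n^{j+1})$ along $O$, with $j\geq0$, then $A_{1,k}=A_{2,k}$ for $k<j+2$, and
\begin{equation}\label{pi}
A_{1,j+2}-A_{2,j+2}=-c\chi\pi_j,\qquad\pi_j=\sum_{k=1}^{j+1}\frac{j!}{k!}\,\frac{Y^k}{(2\omega)^{j+2-k}}.
\end{equation}
In particular, on $O$,
\begin{equation}\label{flux}
\p_\nu(w_1-w_2)=j!\,(2\omega\tau)^{-j-1}c\,h_\tau+O(\tau^{-j-2}).
\end{equation}
\end{lemma}
\begin{proof}
Expand the coefficients in powers of $x_n=Y/\tau$, with $q\sim\sum q^{(k)}x_n^k$. On functions of $(t,x',Y)$ we get
$$\tau^{-2}e^{-i\Theta+\omega Y}\cL_q\,e^{i\Theta-\omega Y}\sim-\p_Y^2+2\omega\p_Y+\sum_{k\geq1}\tau^{-k}Q_k+\sum_{k\geq0}\tau^{-k-2}q^{(k)}Y^k.$$
The differential operators $Q_k$ do not depend on $q$, and their coefficients are polynomials in $Y$. The leading operator maps the polynomials vanishing at $Y=0$ bijectively onto all polynomials, and it maps $\pi_j$ to $Y^j$. We can therefore solve recursively for the amplitudes, with $A_{l,k}|_{Y=0}=0$ for $k\geq1$, and the first difference between them is \eqref{pi}. The truncated sum has the correct initial and boundary values and solves the equation up to $O(\tau^{1-N})$ in $L^\infty$. The $L^r$ estimate with $r>n+2$ bounds the remainder.
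\end{proof}

Finally, by pushing a small part of $\Gamma$ outwards, we obtain a smooth bounded connected open set $D\supset\Omega$ and an open ball $E$ such that
\begin{equation}\label{D}
\overline{D\cap\p\Omega}\subset\Gamma,\qquad\overline E\subset D\setminus\overline\Omega.
\end{equation}

\section{Local uniqueness result}\label{sec_local}
In this section $q_1,q_2\in C^\infty([0,T]\times\overline D)$, and $G_l(t,x;s,y)$ is the Dirichlet heat kernel of $\cL_{q_l}$ on $D$. Thus
\begin{equation}\label{gauss}
0\leq G_l\leq C(t-s)^{-n/2}e^{-|x-y|^2/(4(t-s))}.
\end{equation}

\begin{definition}
A mixed kernel is a smooth function $H(t,x;s,y)$, defined for $0<s<t<T$ and $x,y\in D$, such that $|H|\leq Ce^{C/(t-s)}$ and
\begin{equation}\label{mixed}
(\p_t-\Delta_x+q_1(t,x))H=0,\qquad(-\p_s-\Delta_y+q_2(s,y))H=0.
\end{equation}
An open set $\cU\subset(0,T)\times D$ is regular for $H$ if $q_1=q_2$ on $\cU$, if $H=G_2$ whenever $(t,x)\in\cU$, and if $H=G_1$ whenever $(s,y)\in\cU$.
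\end{definition}

\begin{theorem}\label{thm_loc}
Let $R\in C^\infty([0,T])$ be positive, with $\{|x|\leq\max R\}\subset D$. Suppose that $\cU=\{(t,x):0<t<T,\ |x|<R(t)\}$ is regular for a mixed kernel $H$. If $0<t_0<T$ and $|x_0|=R(t_0)$, then $q_1=q_2$ near $(t_0,x_0)$.
\end{theorem}

We will show that near $(t_0,x_0;t_0,x_0)$ the kernel $H$ has a Gaussian bound, up to a power of $t-s$. Its limit at $t=s$ is then the kernel of a differential operator intertwining the two equations, and this operator must be the identity.

\subsection{Preliminaries}
Both of our Carleman estimates come from the following form of H\"ormander's commutator argument. For semiclassical measures see \cite[Chapter 5]{Zw}.

\begin{lemma}\label{lem_sc}
Let $Z\subset\R^d$ be open and let $\hbar\to0$ along a sequence. Let $\psi_\hbar\to\psi$ in $C^\infty(Z;\R)$, and let $\fp_{l,\hbar}\to\fp_l$ be finitely many convergent sequences of polynomials of degree at most two. Put $P_l=e^{-\psi_\hbar/\hbar}\fp_{l,\hbar}(\hbar\p)e^{\psi_\hbar/\hbar}$, and assume:
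\begin{itemize}
\item[{\bf(C)}] If $z\in Z$, $\zeta\in\C^d$, $\re\zeta=\nabla\psi(z)$ and all $\fp_l(\zeta)$ vanish, then $\psi''(z)(X,\overline X)<0$ for some $X$ in the complex span of the vectors $\nabla\fp_l(\zeta)$.
\end{itemize}
If $W_\hbar\in C_0^\infty(Z)$, $\|W_\hbar\|=1$ and $\|P_lW_\hbar\|=o(\hbar^{1/2})$ for all $l$, then every semiclassical measure $\mathfrak m$ of $(W_\hbar)$ vanishes on $Z\times\R^d$.
\end{lemma}
\begin{proof}
The limiting symbol of $P_l$ at $(z,\xi)$ is $\fp_l(\zeta)$ with $\zeta=\nabla\psi(z)+i\xi$, so $\mathfrak m$ is supported in the common zero set. At a point of this set write $X=\sum c_l\nabla\fp_l(\zeta)$, and put $\fp=\sum c_l\fp_l$ and $P=\sum c_lP_l$. The operator $P$ is a polynomial in the commuting operators $A_j=\hbar\p_j+\p_j\psi_\hbar$, and
\begin{equation}\label{comm}
[A_j^*,A_k]=-2\hbar\,\p_j\p_k\psi_\hbar.
\end{equation}
Hence $\hbar^{-1}[P^*,P]$ has the limiting symbol $e=-2\psi''(\nabla\fp,\overline{\nabla\fp})$, which is positive near the chosen point. Let $B$ quantize a symbol $b$ supported there, with kernel compactly supported in $Z\times Z$. Since $[P,B]=O(\hbar)$ on $L^2$,
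$$o(\hbar)=\|PBW_\hbar\|^2\geq\langle[P^*,P]BW_\hbar,BW_\hbar\rangle=\hbar\int e\,|b|^2\,d\mathfrak m+o(\hbar).$$
Thus $\mathfrak m$ vanishes near the point.
\end{proof}

In our applications the mass of $W_\hbar$ stays on compact subsets of $Z$, up to arbitrarily small errors. Moreover $\hbar\nabla W_\hbar$ is bounded in $L^2$, where $\nabla$ is the gradient in the space variables. The equations then express $\hbar$ times each time derivative, locally, as $f_0+\hbar\,\mathrm{div}f$ with $f_0,f$ bounded in $L^2$. By Plancherel's theorem no mass escapes to infinite frequency, so $\mathfrak m(Z\times\R^d)=1$ and the lemma yields a contradiction.

As a first application we recall a classical estimate. For a small fixed $c>0$ let
$$\psi=-|x|^{-1}+c^2t^2,\qquad Z_0=\{|t|<2/c,\ 1/2<|x|<3\}.$$
Then, for small $\hbar$,
\begin{equation}\label{carl0}
\hbar^{1/2}\|e^{-\psi/\hbar}w\|\leq C\|e^{-\psi/\hbar}(\hbar\p_t-\hbar^2\Delta)w\|,\qquad w\in C_0^\infty(Z_0).
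\end{equation}
Indeed, at a zero of $\fp=\lambda-\zeta\cdot\zeta$ as in (C), over a neighbourhood of $\overline{Z_0}$, we have $|\im\zeta|^2=|x|^{-4}+O(c)$. So $X=(1,-2\zeta)$ satisfies $\psi''(X,\overline X)\leq-4|x|^{-7}+O(c)<0$. Also $\re\langle PW,W\rangle\geq\|\hbar\nabla W\|^2-C\|W\|^2$. A sequence violating \eqref{carl0} would therefore contradict Lemma~\ref{lem_sc}.

We measure the growth of $H$ by the exponent
$$\cE(t,x,y)=\limsup_{\substack{(t',x',s',y')\to(t,x,t,y)\\ s'<t'}}(t'-s')\log|H(t',x';s',y')|.$$
It is upper semicontinuous and bounded above. By interior estimates, the corresponding exponent of $\nabla_{x,y}H$ is at most $\cE$. By \eqref{gauss},
\begin{equation}\label{cross}
\cE(t,x,y)\leq-|x-y|^2/4\quad\text{if }\min(|x|,|y|)<R(t).
\end{equation}
The point of the next lemma is that the error is $o(\eps)$ at depth $\eps$.

\begin{lemma}\label{lem_E}
There is $C$ such that, for all small $\eps>0$,
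$$\cE(t,x,y)\leq-|x-y|^2/5+C\eps^{9/8}$$
whenever $0<t<T$, $|x-y|\leq\eps^{1/2}$ and $\min(|x|,|y|)\leq R(t)+4\eps$.
\end{lemma}
\begin{proof}
We begin with a one-variable statement. Let $\eta$ be small, $0<\delta\leq\eta/8$ and $|x|\leq R(t)+\delta$. Suppose that $A\geq\eta^2$, that $\cE(t,\cdot,y)\leq A$ on the ball $B(x,5\eta)$, and that $0\leq A'\leq\min\{A,(|x-y|-3\eta)_+^2/4\}$. We claim that
\begin{equation}\label{three}
\cE(t,x,y)\leq-\tfrac45A'+CA\delta/\eta.
\end{equation}

By \eqref{cross} we may assume $|x|\geq R(t)$. Put $\varsigma=2\delta/\eta\leq1/4$, and take $x_1$ on the segment $[0,x]$ with $|x-x_1|=(1+\varsigma)\eta$. Then $\cE(t,\cdot,y)\leq-A'$ on $\overline B(x_1,\eta)$ by \eqref{cross}, and $\cE(t,\cdot,y)\leq A$ on $\overline B(x_1,3\eta)$. For $(t',s',y')$ near $(t,t,y)$, with $\theta=t'-s'>0$, set $\hbar=\theta/(C_1A)$ and
$$u(\tilde t,\tilde x)=H(t'+\eta^2\hbar\tilde t,\,x_1+\eta\tilde x;\,s',y').$$
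Then $|(\hbar\p_{\tilde t}-\hbar^2\Delta)u|\leq C\hbar^2|u|$. Fix $C_1\geq12$, depending only on $c$, so that $\eta^2\hbar|\tilde t|\leq\theta/4$ on $Z_0$.

Apply \eqref{carl0} to $u$ times a cutoff that is supported in $Z_0\cap\{|\tilde x|>1-\varsigma\}$ and equals $1$ for $1\leq|\tilde x|\leq2$, $|\tilde t|\leq3/(2c)$. The derivatives of the cutoff are supported in two regions. In the first, $1-\varsigma\leq|\tilde x|\leq1$ and $\psi\geq-1-2\varsigma$. In the second, $\psi\geq-1/2$. Near the point $(0,(x-x_1)/\eta)$ we have $\psi<-1+\varsigma$. Interior estimates turn the resulting $L^2$ bound into a pointwise one, at the cost of a power of $\hbar$. Passing to the limit we get
$$\cE(t,x,y)\leq\max\{3\varsigma C_1A-\tfrac45A',\ -\tfrac14C_1A+\tfrac43A\},$$
which proves \eqref{three}. Reversing time gives the same statement with $x$ and $y$ exchanged.

We use \eqref{three} three times. First, in the variable $y$, with fixed $\eta$ and $A$ and with $A'=0$, it gives $\cE\leq C\delta$ for $|y|\leq R(t)+\delta$. Next, in the variable $x$, with $\eta=\delta^{1/2}$, $A=C\delta$ and $A'=0$, it gives
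$$\cE\leq C\delta^{3/2}\quad\text{for }|x|,|y|\leq R(t)+\delta.$$
Finally let $x,y$ be as in the lemma, say with $|x|\leq R(t)+4\eps$, and let $\eta=\eps^{5/8}$. The last bound, with $\delta=2\eps^{1/2}$, allows us to take $A=C\eps^{3/4}$. Then \eqref{three}, with $\delta=4\eps$, yields $\cE\leq-(|x-y|-3\eta)_+^2/5+C\eps^{9/8}$. This suffices, since $\eta|x-y|\leq\eps^{9/8}$.
\end{proof}

\subsection{A Carleman estimate for the pair of heat operators}
We introduce the variables and operators
$$\theta=t-s,\qquad\bar t=\frac{t+s}2,\qquad m=\frac{x+y}2,\qquad r=x-y,$$
$$L_+=\p_\theta-\Delta_r-\tfrac14\Delta_m,\qquad L_-=\p_{\bar t}-2\nabla_m\cdot\nabla_r.$$
The system \eqref{mixed} is equivalent to
\begin{equation}\label{pair}
L_+H=-\tfrac12(q_1(t,x)+q_2(s,y))H,\qquad L_-H=-(q_1(t,x)-q_2(s,y))H.
\end{equation}
For small $\eps>0$ define
$$d_0=|m|-R(\bar t),\qquad d=d_0+(\bar t-t_0)^2,\qquad\rho=d/\eps-1,$$
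and let $\cO=\{(\bar t,m):d_0>-\eps,\ d<3\eps\}$. This is a thin shell around the sphere $\{\bar t=t_0,\ |m|=R(t_0)\}$, and $|\rho|<2$ on it.

Fix a smooth function $g>0$ on $\R$ such that $g'/g$ is nonincreasing, $g(\rho)=e^\rho$ for $\rho\leq0$, and $g'/g=2/\rho$ for $\rho\geq3$. With a small constant $c_*>0$, put
$$\gamma_j=c_*\eps\,j^{-2}g(j\rho),\qquad\beta=|\nabla_m\log\gamma_j|=\frac j\eps\,\frac{g'}g(j\rho),\qquad j=1,2,\ldots$$
We have $|\p_j\log\gamma_j|\leq4$ on $\cO$, and $\gamma_j=\gamma_{j+1}$ for $\rho\geq3/j$. Hence on $\cO$
\begin{gather}
e^{-4}\leq\gamma_{j+1}/\gamma_j\leq e^4,\qquad|\gamma_{j+1}-\gamma_j|\leq Cj^{-2},\label{g1}\\
\gamma_j\geq c_*\eps/C\ \text{ if }j=1\text{ or }\rho\geq1,\qquad\gamma_j\leq e^{-j/2}\ \text{ if }\rho\leq-1/2.\label{g2}
\end{gather}
On the larger set $\{d_0>-2\eps,\ d<4\eps\}$, direct differentiation gives
\begin{equation}\label{g3}
\begin{gathered}
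\frac1{C\eps}\leq\beta\leq\frac j\eps,\qquad\gamma_j\beta^2\leq\frac{Cc_*}\eps,\\
\nabla_m^2\log\gamma_j\leq C\beta\,\mathrm{Id},\qquad|\nabla_{\bar t,m}^l\log\gamma_j|\leq C_l\beta^l\quad(l\geq1).
\end{gathered}
\end{equation}
The one-sided bound for the Hessian uses the concavity of $\log g$. The constants in \eqref{g1}--\eqref{g3} are independent of $j$, $\eps$ and $c_*$.

Fix a smooth nondecreasing function $\iota$ that equals $1$ on $(-\infty,0]$ and $e^4$ on $[1,\infty)$. For $N\geq1$ and $\sigma_0\in\R$ define
$$\Phi(\sigma)=N\sigma+e^\sigma\iota(\sigma-\sigma_0),\qquad\Psi_{j,\sigma_0}=\Phi\Big(\log\frac{\gamma_j}\theta\Big)-\frac{|r|^2}{8\theta},\qquad\theta_j=\frac{\eps^2}{Nj^2}.$$
Uniformly in $N$ and $\sigma_0$,
\begin{equation}\label{Phi}
N+e^\sigma\leq\Phi'\leq N+Ce^\sigma,\qquad|\Phi^{(l)}|\leq C_l\Phi'\quad(l\geq1).
\end{equation}

\begin{proposition}\label{prop_carl}
If $\eps+c_*$ is small enough, there are $C$ and $N_0$ such that
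$$N^{1/2}\|e^{-\Psi}w\|\leq C\big(\|\theta e^{-\Psi}L_+w\|+\|e^{-\Psi}L_-w\|\big),\qquad\Psi=\Psi_{j,\sigma_0},$$
for all $N\geq N_0$, $j\geq1$, $\sigma_0\in\R$ and $w\in C_0^\infty((0,\theta_j)\times\cO\times\R^n)$.
\end{proposition}
\begin{proof}
\emph{Step 1: rescaling.} Fix $(\theta_*,\bar t_*,m_*)\in(0,\theta_j)\times\cO$. Evaluate $\beta$ and $k=\Phi'(\log(\gamma_j/\theta))$ at this point, and put
$$\hbar=1/k\leq1/N,\qquad\ell=\beta^{-1}(\theta_*/k)^{1/2}\leq1,\qquad\kappa=k\theta_*\beta^2/4.$$
By \eqref{g3}, \eqref{Phi} and the choice of $\theta_j$, we have $\kappa\leq1+Cc_*/\eps$. Substitute
$$\theta=\theta_*\theta',\qquad\bar t=\bar t_*+\ell t',\qquad m=m_*+m'/\beta,\qquad r=(k\theta_*)^{1/2}r',$$
and drop the primes. Then $\hbar\theta_*L_+=\fp_+(\hbar\p)$ and $\hbar\ell L_-=\fp_-(\hbar\p)$, where
$$\fp_+=\lambda-\zeta\cdot\zeta-\kappa\,\xi\cdot\xi,\qquad\fp_-=\lambda'-2\,\xi\cdot\zeta,$$
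and $(\lambda,\lambda',\xi,\zeta)$ are dual to $(\theta,t,m,r)$. Up to an additive constant $\Psi=\psi/\hbar$, where
$$\psi=\Phi_*(\phi(t,m)-\log\theta)-\frac{|r|^2}{8\theta}.$$
Here $\phi$ is $\log\gamma_j$ minus its value at the centre, and $\Phi_*$ is the translate of $\hbar\Phi$ with $\Phi_*(0)=0$ and $\Phi_*'(0)=1$.

By \eqref{g3} and \eqref{Phi} there is a box $Q$ in the variables $(\theta,t,m)$, centred at $(1,0,0)$ and independent of all parameters, with the following properties. The functions $\phi$ and $\Phi_*$ are bounded in $C^\infty$ on the relevant sets; the numbers $\theta$, $\Phi_*'$ and $|\nabla_m\phi|$ lie in $[1/2,2]$ on $Q$; and $|\p_t\phi|\leq C\hbar^{1/2}$ and $\nabla_m^2\phi\leq C\eps\,\mathrm{Id}$ there. Since $\eps(1+\kappa)\leq C(\eps+c_*)$, smallness of $\eps+c_*$ gives
\begin{equation}\label{hess}
\frac{\nabla_m^2\phi}{|\nabla_m\phi|^2}\leq\frac{\mathrm{Id}}{32\,(1+2\kappa\theta\Phi_*'|\nabla_m\phi|^2)}\quad\text{on }Q.
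\end{equation}
From now on $\eps$ and $c_*$ are fixed, so that $\kappa$ is bounded.

Let $P_\pm=e^{-\psi/\hbar}\fp_\pm(\hbar\p)e^{\psi/\hbar}$, let $Q'$ be the concentric box of half the size, and set $\tn W=\|W\|+\|rW\|+\|\hbar\nabla_{m,r}W\|$. We claim that, for small $\hbar$ and uniformly in the other parameters,
\begin{equation}\label{locest}
\tn W\leq C\hbar^{-1/2}(\|P_+W\|+\|P_-W\|),\qquad W\in C_0^\infty(Q'\times\R^n).
\end{equation}

\emph{Step 2: the claim with an error term.} Integration by parts gives
\begin{multline*}
\re\langle P_+W,W\rangle=\|\hbar\nabla_rW\|^2+\kappa\|\hbar\nabla_mW\|^2\\
+\langle(\p_\theta\psi-|\nabla_r\psi|^2-\kappa|\nabla_m\psi|^2)W,W\rangle.
\end{multline*}
The last coefficient is at least $|r|^2/(16\theta^2)-C$. Thus
$$\|rW\|+\|\hbar\nabla_rW\|\leq C(\|W\|+\|P_+W\|).$$
In the notation of \eqref{comm}, $P_-=A_t-2A_m\cdot A_r$. The operators $A_r,A_r^*$ commute with $A_t,A_m$ and their adjoints, and $[A_{r_i}^*,A_{r_l}]=\hbar\delta_{il}/(2\theta)$. It follows that
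$$[P_-^*,P_-]=\frac{2\hbar}\theta\,A_m^*\cdot A_m+\hbar\,\mathcal Q,$$
where $\mathcal Q$ is a polynomial of degree two in $A_r,A_r^*$, with bounded coefficients independent of $r$. As $\|P_-W\|^2\geq\langle[P_-^*,P_-]W,W\rangle$, we get
$$\|\hbar\nabla_mW\|\leq C(\hbar^{-1/2}\|P_-W\|+\|W\|+\|rW\|+\|\hbar\nabla_rW\|).$$
So \eqref{locest} holds with $C\|W\|$ added on the right.

\emph{Step 3: removal of the error term.} If \eqref{locest} fails, there is a sequence with $\hbar\to0$, $\|W_\hbar\|=1$ and $\|P_\pm W_\hbar\|=o(\hbar^{1/2})$. By Step 2 the norms $\tn{W_\hbar}$ are bounded, so no mass escapes in $r$ or in frequency. We may assume that $\kappa$, $\Phi_*$ and $\phi$ converge. The limit weight is independent of $t$ and satisfies \eqref{hess}. Lemma~\ref{lem_sc} gives a contradiction once we verify (C) for this limit.

Condition (C) is unchanged by dilations as in Step 1 and by a common rotation of $m$ and $r$. At the point under consideration we may therefore assume
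$$\theta=1,\qquad\Phi_*'=1,\qquad\nabla_m\phi=e_1,\qquad\nabla_m^2\phi\leq\frac{\mathrm{Id}}{32(1+2\kappa)},$$
where $\kappa$ now stands for the former quantity $\kappa\theta\Phi_*'|\nabla_m\phi|^2$. Then $\re\lambda=-1+|r|^2/8$, $\re\xi=e_1$ and $\re\zeta=-r/4$. The equation $\re\fp_+=0$ becomes
\begin{equation}\label{char}
|\zeta|^2+\kappa|\xi|^2=1+2\kappa.
\end{equation}
Take $X=\alpha\nabla\fp_++\frac12\nabla\fp_-$ with $\alpha=-\zeta_1/(1+2\kappa\xi_1)$. Its relevant components are
$$X_\theta=\alpha,\qquad X_m=-2\kappa\alpha\xi-\zeta,\qquad X_r=-2\alpha\zeta-\xi.$$
The choice of $\alpha$ means that $X_m\cdot e_1=X_\theta$. So $X$ annihilates $\phi-\log\theta$, and $\Phi_*''$ does not contribute to the Hessian:
$$\psi''(X,\overline X)=|\alpha|^2+\nabla_m^2\phi(X_m,\overline{X_m})-\tfrac14|X_r-\alpha r|^2.$$
Put $S=(1+2\kappa)|\alpha|^2$. Since $r=-2(\zeta+\bar\zeta)$, we have $X_r-\alpha r=2\alpha\bar\zeta-\xi$, and the first component of this vector has real part $-2S-1$. By \eqref{char},
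$$|X_m|^2\leq2|\zeta|^2+8\kappa^2|\alpha|^2|\xi|^2\leq(1+2\kappa)(2+4S).$$
Consequently
$$\psi''(X,\overline X)\leq S+\frac{2+4S}{32}-\Big(S+\frac12\Big)^2=-S^2+\frac S8-\frac3{16}<0.$$
This proves (C), and with it \eqref{locest}.

\emph{Step 4: summation.} The numbers $\theta$, $k$, $\beta$ and $\ell$ vary by bounded factors on each box. Hence there is a partition of unity $(\chi_i)$ on $(0,\theta_j)\times\cO$, subordinate to boxes $Q_i'$ with bounded overlap, whose members are uniformly bounded in $C^\infty$ in their rescaled variables \cite[Section 1.4]{Ho}. Let $W=e^{-\Psi}w$. A subscript $i$ will denote a norm over $Q_i'\times\R^n$, computed with the scales of that box and with the original Lebesgue measure. We have $\|[P_\pm,\chi_i]W\|\leq C\hbar\tn W_i$, so \eqref{locest} gives
$$N\tn{\chi_iW}_i^2\leq C\big(\|\theta e^{-\Psi}L_+w\|_i^2+\|e^{-\Psi}L_-w\|_i^2+\tn W_i^2\big).$$
Overlapping boxes have comparable scales, whence $\sum\tn W_i^2\leq C\sum\tn{\chi_iW}_i^2$. We sum over $i$ and absorb the last term by taking $N$ large.
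\end{proof}

\subsection{Proof of Theorem~\ref{thm_loc}}
\begin{lemma}\label{lem_poly}
There is $N'$ such that $|H|\leq C\theta^{-N'}e^{-|r|^2/(8\theta)}$ for $(\bar t,m)$ near $(t_0,x_0)$ and for small $\theta$ and $|r|$.
\end{lemma}
\begin{proof}
Fix $c_*$ small. Since $\min(|x|,|y|)^2\leq|m|^2+|r|^2/4$, there is $c_2\in(0,1)$, independent of $\eps$, such that
\begin{equation}\label{mid}
\min(|x|,|y|)\leq R(\bar t)+d_0+\eps/4\quad\text{if }(\bar t,m)\in\cO,\ |r|\leq r_0:=c_2\eps^{1/2}.
\end{equation}
Let $\chi\in C_0^\infty(\cO\times\{|r|<r_0\})$ equal $1$ where $d_0\geq-\eps/2$, $d\leq2\eps$ and $|r|\leq r_0/2$. By Lemma~\ref{lem_E} and compactness, on the support of $\chi$ and for $\theta\leq\eps^2$,
\begin{equation}\label{apriori}
|H|+|\nabla_{m,r}H|\leq C_\eps\exp\frac{C_2\eps^{9/8}-|r|^2/5}\theta,
\end{equation}
with $C_2$ independent of $\eps$. Fix $\eps$ so small that $C_2\eps^{9/8}$ is less than both $(\frac15-\frac18)r_0^2/4$ and the number $c_*\eps/C$ in \eqref{g2}. Then fix $N\geq\max\{N_0,n\}$ so large that the potentials in \eqref{pair} can be absorbed in Proposition~\ref{prop_carl}. The constants below may depend on these choices, but not on $j$ or $\sigma_0$.

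As $\sigma_0\to\infty$, the weight $\Psi_{j,\sigma_0}$ decreases to the weight $\Psi_j$ given by
$$e^{-\Psi_j}=(\theta/\gamma_j)^N\exp\frac{|r|^2/8-\gamma_j}\theta.$$
We first check that
\begin{equation}\label{errors}
e^{-\Psi_j}\,|[L_\pm,\chi]H|\leq C^j,\qquad0<\theta<\theta_1.
\end{equation}
By \eqref{g1} and \eqref{g2}, $\gamma_j^{-N}\leq C^j$. Where $d\geq2\eps$ or $|r|\geq r_0/2$, the bound \eqref{errors} follows from \eqref{apriori}, \eqref{g2} and the choice of $\eps$. Where $d_0\leq-\eps/2$, one of the points $(t,x)$, $(s,y)$ lies in a fixed compact subset of $\cU$, by \eqref{mid}. There \eqref{gauss} and interior estimates on parabolic cylinders of radius $\theta$ give $|H|+|\nabla_{m,r}H|\leq C\theta^{-n/2-1}e^{-|r|^2/(4\theta)}$. This proves \eqref{errors}.

Let $B_j$ be the $L^2$ norm of $e^{-\Psi_j}\chi H$ over $\{0<\theta<\theta_1\}$. By \eqref{apriori} and \eqref{g2}, $B_1<\infty$. Suppose that $B_j<\infty$. Since $e^4\gamma_{j+1}\geq\gamma_j$, the difference $\Psi_{j+1,\sigma_0}-\Psi_j$ is bounded below for each $\sigma_0$. Hence $e^{-\Psi_{j+1,\sigma_0}}\chi H$ is square integrable.

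Let $\chi_1\in C_0^\infty([0,1))$ equal $1$ on $[0,1/2]$. Apply Proposition~\ref{prop_carl}, with the weight $\Psi_{j+1,\sigma_0}$, to
$$w=\chi_1(\theta/\theta_{j+1})\,(1-\chi_1(\theta/\delta))\,\chi H.$$
The commutators of $\theta L_+$ with the two cutoffs in $\theta$ are bounded functions, uniformly in $j$ and $\delta$. The contribution of the second one tends to zero as $\delta\to0$, by the integrability just noted. Letting next $\sigma_0\to\infty$ and using \eqref{errors}, we obtain
$$B_{j+1}\leq C\|e^{-\Psi_{j+1}}\chi H\|_{L^2(\theta_{j+1}/2<\theta<\theta_1)}+C^{j+1}.$$
For $\theta>\theta_{j+1}/2$ we have $|\Psi_{j+1}-\Psi_j|\leq4N+Cj^{-2}/\theta\leq C$, by \eqref{g1}. Thus $B_{j+1}\leq CB_j+C^{j+1}$, and so $B_j\leq C^j$ with a larger $C$.

If $d\leq\eps/2$ and $e^{-j/2}\leq\theta\leq e^{-(j-1)/2}$, then $\gamma_j\leq\theta$ by \eqref{g2}, and therefore $e^{-\Psi_j}\geq e^{-1}e^{|r|^2/(8\theta)}$. On this range of $\theta$, the factor $C^j$ is bounded by a constant times a fixed power of $1/\theta$. Summing over $j$, we find $N''$ such that $\theta^{N''}e^{|r|^2/(8\theta)}\chi H$ is square integrable on $\{d<\eps/2,\ \theta<\theta_1\}$. Interior estimates for the two equations \eqref{mixed}, on cylinders of radius $\theta$, give the pointwise bound.
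\end{proof}

We can now finish the proof of Theorem~\ref{thm_loc}. Let $\varphi(\bar t,m,r)$ be a test function supported near $(t_0,x_0,0)$. By Lemma~\ref{lem_poly} and the first equation in \eqref{pair}, every $\theta$-derivative of $\langle H(\theta),\varphi\rangle$ is $O(\theta^{-N'})$, with the same $N'$. Repeated integration shows that $H(\theta)$ converges, as $\theta\to0$, to a distribution $\mathcal T$ of finite order. It is supported in $\{r=0\}$ by Lemma~\ref{lem_poly}, so that
$$\mathcal T=\sum_{|\alpha|\leq l}c_\alpha(\bar t,m)\,\p^\alpha\delta(r)$$
with distributions $c_\alpha$. For $(\bar t,m)\in\cU$ we have $H=G_1$ near $r=0$, and hence $\mathcal T=\delta(r)$. The second equation in \eqref{pair} gives
\begin{equation}\label{inter}
\big(L_-+q_1(\bar t,m+r/2)-q_2(\bar t,m-r/2)\big)\mathcal T=0.
\end{equation}
The terms of order $l+1$ in \eqref{inter} say that
$$\zeta\cdot\nabla_m\sum_{|\alpha|=l}c_\alpha\zeta^\alpha=0\quad\text{for all }\zeta\in\R^n.$$
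For $\zeta$ in a small open cone about $x_0$, every point close to $(t_0,x_0)$ is joined to $\cU$ by a short segment parallel to $(0,\zeta)$. If $l\geq1$, it follows that $\sum_{|\alpha|=l}c_\alpha\zeta^\alpha=0$ near $(t_0,x_0)$ for these $\zeta$, so all the top coefficients vanish there. Repeating the argument we reach $l=0$, where it gives $c_0=1$. Thus $\mathcal T=\delta(r)$ near $(t_0,x_0)$, and \eqref{inter} becomes $q_1(\bar t,m)=q_2(\bar t,m)$.\qed

\section{Proof of Theorem~\ref{thm_lin}}\label{sec_global}
Suppose that $\Lambda^\Gamma_{q_1}=\Lambda^\Gamma_{q_2}$. By \eqref{flux} and induction on $j$, the difference $q_1-q_2$ is flat on $\Gamma_T$. With $D$ and $E$ as in \eqref{D}, we can therefore extend the potentials smoothly to $[0,T]\times\overline D$ so that they agree outside $\Omega$. Let $U_l$ and $G_l$ be their evolution operators and heat kernels on $D$.

\begin{lemma}\label{lem_H}
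There is a mixed kernel for which $(0,T)\times E$ is regular.
\end{lemma}
\begin{proof}
Let $F\in C_0^\infty((0,T)\times E)$, and let $u_l$ solve $\cL_{q_l}u_l=F$ on $(0,T)\times D$ with zero initial and boundary values. The trace $h$ of $u_1$ on $\Sigma$ is smooth, and it vanishes for small $t$ and outside a compact subset of $\Gamma$. By causality the hypothesis applies to $h$. So $w_{q_2}^h-w_{q_1}^h$ vanishes on $\Sigma$, and its normal derivative vanishes on $\Gamma_T$. Adding its extension by zero to $u_1$ produces a solution of the problem for $u_2$. Hence $u_1=u_2$ on $(0,T)\times E$, that is,
\begin{equation}\label{GG}
G_1=G_2\quad\text{for }x,y\in E.
\end{equation}

Given $0<s<t<T$ and $\phi\in L^2(D)$, there is exactly one $\tilde\phi\in L^2(D)$ such that
\begin{equation}\label{defH}
U_1(t',t)\tilde\phi=U_2(t',s)\phi\quad\text{on }E,\qquad t<t'<T.
\end{equation}
Uniqueness follows from (UC). For existence, take the control $F$ given by (NC) for $q_2$, and put $\tilde\phi=\int_s^tU_1(t,s')F(s')\,ds'$; then \eqref{defH} follows from \eqref{GG}. Thus $\mathcal H(t,s)\phi=\tilde\phi$ defines a linear operator of norm at most $Ce^{C/(t-s)}$. By uniqueness,
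$$\mathcal H(t,s)=U_1(t,t')\,\mathcal H(t',s')\,U_2(s',s),\qquad s<s'<t'<t.$$
Hence $\mathcal H(t,s)$ has a smooth kernel $H$ satisfying \eqref{mixed}. Letting $s',t'$ trisect $[s,t]$ and using \eqref{gauss}, we get $|H|\leq Ce^{C/(t-s)}$.

Letting $t'\to t$ in \eqref{defH} gives $H=G_2$ for $x\in E$. If $\phi$ is supported in $E$, then $\tilde\phi=U_1(t,s)\phi$ satisfies \eqref{defH} by \eqref{GG}. So $H=G_1$ for $y\in E$.
\end{proof}

Suppose now that $(0,T)\times B(x_*,R_0)$ is regular and that $\overline B(x_*,R_1)\subset D$, with $R_1>R_0$. For $\vartheta\in C_0^\infty((0,T);[0,1])$ consider the sets
$$\cU_\lambda=\{(t,x):0<t<T,\ |x-x_*|<R_0/2+\lambda\vartheta(t)\},\qquad0\leq\lambda\leq R_1-R_0/2.$$
If $q_1=q_2$ on $\cU_\lambda$, then $\cU_\lambda$ is regular. To see this, apply (UC) to $H-G_2$ in $(t,x)$, and to $H-G_1$ in $(s,y)$, on short cylinders centred at $x_*$ and contained in $\cU_\lambda$. The set of $\lambda$ with this property is closed and contains $0$. It is also open, by Theorem~\ref{thm_loc} and the compactness of the support of $\vartheta$. As $\vartheta$ is arbitrary, $(0,T)\times B(x_*,R_1)$ is regular.

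Every point of $D$ can be reached from $E$ by a finite chain of such balls. Hence $q_1=q_2$.\qed

\section{Proofs of Theorem~\ref{thm_main} and Proposition~\ref{prop_non}}\label{sec_main}
The next lemma separates the potential from an unknown weight. It is here that we need $n\geq2$.

\begin{lemma}\label{lem_Q}
Let $q_1,q_2\in C^\infty(\overline M)$, and let $V_1,V_2\in L^1(M)$ be real and smooth on $(0,T)\times\overline\Omega$. Suppose that
\begin{equation}\label{Q}
\int_MV_1|w_{q_1}^h|^2\,dt\,dx=\int_MV_2|w_{q_2}^h|^2\,dt\,dx\quad\text{for all }h\in C_0^\infty(\Gamma_T;\C).
\end{equation}
Then $q_1-q_2$ is flat at every point of $\Gamma_T$ at which $V_1$ is not flat.
\end{lemma}
\begin{proof}
The set of points of $\Gamma_T$ at which neither function is flat is open. Suppose that it is nonempty. Take the least order of vanishing of $V_1$ on this set and pass to the open subset where it is attained; then do the same for $q_1-q_2$. We obtain a nonempty open set $O$, which we may take inside a chart, along which
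$$V_1=b\,x_n^\ell+O(x_n^{\ell+1}),\qquad q_1-q_2=c\,x_n^j+O(x_n^{j+1}),$$
with $b$ and $c$ nowhere zero. Put $K=j+\ell+2$, and let $w_1,w_2$ be as in Lemma~\ref{lem_layer}. From \eqref{pi},
$$\re\int_0^\infty Y^\ell\pi_j\,e^{-2Y\re\omega}\,dY=\frac{S(\arg\omega)}{(2\re\omega)^{K+1}},$$
where
$$S(\vartheta)=\sum_{k=1}^{j+1}\frac{j!\,(\ell+k)!}{k!}\,(\cos\vartheta)^{j+2-k}\cos((j+2-k)\vartheta).$$
The remainders in Lemma~\ref{lem_layer} are negligible because $V_1,V_2\in L^1(M)$. Therefore
$$\int_MV_1(|w_2|^2-|w_1|^2)=\tau^{-K-1}\int_O\frac{2bc\,S(\arg\omega)\,\chi^2}{(2\re\omega)^{K+1}}+O(\tau^{-K-2}).$$
By \eqref{Q}, the left side equals $\int_M(V_1-V_2)|w_2|^2$. If $V_1-V_2=e_kx_n^k+O(x_n^{k+1})$ along $O$, this integral is
$$\tau^{-k-1}\int_O\frac{k!\,e_k\,\chi^2}{(2\re\omega)^{k+1}}+O(\tau^{-k-2}).$$
As $\chi$ is arbitrary, we find successively that $e_0=\dots=e_{K-1}=0$, and then that
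$$K!\,e_K=2bc\,S(\arg\omega)\quad\text{on }O$$
for every $(\sigma,\xi)\neq0$. The choice $\sigma=0$, $\xi\neq0$ gives $\arg\omega=0$, while $\sigma=1$, $\xi=0$ gives $\arg\omega=\pi/4$. Since $S(\pi/4)<S(0)$ term by term, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
For $f\in\mathcal K_I$ and $l=1,2$, let $u_l^f$ solve \eqref{semi} with $a=a_l$, and put
$$q_l^f=\p_\mu a_l(t,x,u_l^f),\qquad b_l^f=\p_\mu^2a_l(t,x,u_l^f).$$
Let $v_l^f$ be given by Lemma~\ref{lem_v} for the potential $q_l^f$, and let $w_l^h$ solve \eqref{lin} with this potential. If $h\in C_0^\infty(\Gamma_T)$ is real, then $f+\eps h\in\mathcal K_I$ for small $\eps$. By the implicit function theorem, $u_l^{f+\eps h}$ is smooth in $(\eps,t,x)$ up to the boundary. Its first $\eps$-derivative at $0$ is $w_l^h$. Its second derivative has zero initial and boundary values, and $\cL_{q_l^f}$ maps it to $-b_l^f(w_l^h)^2$. By \eqref{rep},
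$$\p_\eps^2\cM_{a_l}(f+\eps h)|_{\eps=0}=\int_Mb_l^fv_l^f\,(w_l^h)^2\,dt\,dx.$$
Applying this to the real and imaginary parts of $h$, we see that \eqref{Q} holds with $q_l=q_l^f$ and $V_l=b_l^fv_l^f$, for every $f\in\mathcal K_I$.

\emph{Step 1: recovery of a Dirichlet-to-Neumann map.} Let $J\subset(0,T)$ be any open interval. By (N) there is a least $\ell$ such that $\p_{x_n}^\ell\p_\mu^2a_1$ does not vanish identically on $J\times\Gamma\times I$. Near this set, $\p_\mu^2a_1=x_n^\ell\tilde a$ with $\tilde a$ smooth. Fix $z_0=(t_0,x_0)\in J\times\Gamma$ and $\mu_0\in I$ with $\tilde a(z_0,\mu_0)\neq0$.

Consider first $f\in\mathcal K_I$ with $f(z_0)=\mu_0$. Choose a neighbourhood $O=J'\times\Gamma'\Subset J\times\Gamma$ of $z_0$ on whose closure $\tilde a(z,f(z))\neq0$. For real $h$ and small $\eps$, the same holds for $f+\eps h$. By Lemma~\ref{lem_v}, the weight $b_1^{f+\eps h}v_1^{f+\eps h}$ then vanishes to order exactly $\ell+1$ on $O$. Lemma~\ref{lem_Q} shows that $q_1^{f+\eps h}-q_2^{f+\eps h}$ is flat on $O$. Differentiating in $\eps$, and then using linearity in $h$, we find that
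$$b_1^fw_1^h-b_2^fw_2^h\ \text{ is flat on }O\text{ for all }h\in C_0^\infty(\Gamma_T;\C).$$
Choose $h_0\in C_0^\infty(\Gamma_T)$ equal to $1$ on $O$, and eliminate $b_2^f$ between the statements for $h$ and $h_0$. As $b_1^f$ vanishes to order exactly $\ell$, the function $w_1^hw_2^{h_0}-w_1^{h_0}w_2^h$ is flat on $O$. Its normal derivative gives
$$\p_\nu(w_1^h-w_2^h)=h\,\p_\nu(w_1^{h_0}-w_2^{h_0})\quad\text{on }O.$$
For $h=h_\tau$ the left side is $O(\tau^{-1})$ by \eqref{flux}, while $|h_\tau|=|\chi|$. So the last factor is zero, and $\p_\nu w_1^h=\p_\nu w_2^h$ on $O$ for every $h$. Theorem~\ref{thm_lin}, applied on the time interval $J'$ with the patch $\Gamma'$, yields
\begin{equation}\label{slice}
q_1^f(t_0,\cdot)=q_2^f(t_0,\cdot)\quad\text{on }\Omega.
\end{equation}

\emph{Step 2: general inputs.} Let $f\in\mathcal K_I$ be arbitrary. Take $\chi_k\in C_0^\infty(\Gamma_T;[0,1])$ with $\chi_k(z_0)=1$ and with supports shrinking to $z_0$. Then \eqref{slice} holds for the inputs $f_k=f+\chi_k(\mu_0-f)\in\mathcal K_I$. They all lie between two fixed elements of $\mathcal K_I$, so the solutions $u_l^{f_k}$ are uniformly bounded by the comparison principle. Hence $u_l^{f_k}-u_l^f$ solves a linear equation with a uniformly bounded potential, and
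$$|u_l^{f_k}-u_l^f|\leq Cw_0^{\chi_k},$$
where $w_0^{\chi_k}$ solves \eqref{lin} with $q=0$. The right side tends to zero at every point of $M$. Thus \eqref{slice} holds for $f$.

\emph{Step 3: conclusion.} Every interval $J$ contains a time $t_0$ as above. By continuity, $q_1^f=q_2^f$ on $M$ for all $f\in\mathcal K_I$. For $0\leq\lambda\leq1$, the functions $\p_\lambda u_1^{\lambda f}$ and $\p_\lambda u_2^{\lambda f}$ therefore solve the same linear problem. Integration in $\lambda$ gives $u_1^f=u_2^f$. So the reachable sets coincide, and \eqref{semi} shows that $a_1=a_2$ on them.
\end{proof}

Only the Hessians of the measurements entered this proof, and no relation between $v_1^f$ and $v_2^f$ was used. Theorem~\ref{thm_main} therefore remains true if $\cM_{a_1}$ and $\cM_{a_2}$ are taken at different boundary points: the position of the sensor need not be known.

\begin{proof}[Proof of Proposition~\ref{prop_non}]
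Let $q=\p_\mu a(\cdot,\cdot,0)$, and let $v$ be given by Lemma~\ref{lem_v}. Take a nonzero $\psi\geq0$ in $C_0^\infty((t_1,T)\times\Omega)$, and put
$$\tilde q=-\frac{\cL_q^*\psi}{v+\psi}.$$
Then $\tilde q\neq0$ by uniqueness for the backward equation, and $\cL^*_{q+\tilde q}\psi=-\tilde qv$. Let $u$ and $\tilde u$ solve \eqref{semi} for $a$ and $a+\tilde q\mu$, with the same input $f\in\mathcal K_I$. They agree up to time $t_1$ and solve linear equations afterwards. So $\tilde u$ exists on $\overline M$, and $\cL_q(\tilde u-u)=-\tilde q\tilde u$. By \eqref{rep},
\[\p_\nu(\tilde u-u)(T,p)=\int_M\tilde qv\,\tilde u=-\int_M\psi\,\cL_{q+\tilde q}\tilde u=0.\qedhere\]
\end{proof}

\section{Completeness of products of forward solutions}\label{sec_prod}
The completeness theorem of \cite{FKU} concerns products of a forward and a backward solution of the free heat equation. Our measurement provides just one backward solution, so we need products of two forward ones.

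\begin{proposition}\label{prop_prod}
Let $q$ be H\"older continuous on $\overline M$ and let $V\in L^1(M)$. If $\int_MVw_q^fw_q^h\,dt\,dx=0$ for all $f,h\in C_0^\infty(\Gamma_T)$, then $V=0$.
\end{proposition}
\begin{proof}
Let $D$ and $E$ be as in \eqref{D}. Extend $q$ to a H\"older continuous function on $[0,T]\times\overline D$, and extend $V$ by zero. Let $G(s,z;t,x)$ be the Dirichlet heat kernel on $D$, set equal to zero for $s\leq t$.

For $F\in C_0^\infty((0,T)\times E)$, let $u_F$ be the solution on $(0,T)\times D$ with source $F$ and zero initial and boundary values. Its trace on $\Sigma$ is the limit of a bounded sequence in $C_0^\infty(\Gamma_T)$, locally uniformly for $t<T$. By the maximum principle and dominated convergence, $\int_MVu_Fu_{F'}=0$ for any two such sources. Thus the function
$$K(t,x;t',y)=\int_MV(s,z)\,G(s,z;t,x)\,G(s,z;t',y)\,ds\,dz$$
vanishes as a distribution for $x,y\in E$. It is continuous there, since $\overline E\cap\overline\Omega=\emptyset$. In particular $Z(t,x,y)=K(t,x;t,y)$ vanishes on $(0,T)\times E\times E$.

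By the Gaussian bound for $G$, we have $Z\in L^1((0,T)\times D\times D)$. The product $G(s,z;t,x)G(s,z';t,y)$ is the Dirichlet heat kernel on $D\times D$ for the potential $q(t,x)+q(t,y)$. Hence
$$\big(-\p_t-\Delta_x-\Delta_y+q(t,x)+q(t,y)\big)Z=V(t,x)\,\delta(x-y)$$
in the sense of distributions. Off the diagonal $\{x=y\}$ the right side is zero, and local regularity places $Z$ in the class required by (UC). The complement of the diagonal in $D\times D$ is connected, because $n\geq2$. So $Z=0$ off the diagonal, and thus almost everywhere. The equation now gives $V=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_an}]
Let $q$ be the common linear coefficient, and let $v$ be given by Lemma~\ref{lem_v}. If $a_1\neq a_2$, analyticity provides a least $k\geq2$ for which $c=\p_\mu^k(a_1-a_2)(\cdot,\cdot,0)/k!$ is not identically zero. Let $u_1,u_2$ be the solutions with input $\eps f$. Then $u_l=\eps w_q^f+O(\eps^2)$ uniformly on $M$, and
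$$\cL_q(u_1-u_2)=-\eps^kc\,(w_q^f)^k+O(\eps^{k+1})+O(\eps)\,(u_1-u_2).$$
The maximum principle gives $u_1-u_2=O(\eps^k)$. From \eqref{rep} and the equality of the measurements we conclude that $\int_Mcv\,(w_q^f)^k=0$ for all real $f\in C_0^\infty(\Gamma_T)$. By polarization,
$$\int_Mcv\,(w_q^{f_0})^{k-2}\,w_q^f\,w_q^h\,dt\,dx=0\quad\text{for all }f_0,f,h\in C_0^\infty(\Gamma_T).$$
Proposition~\ref{prop_prod} shows that $cv\,(w_q^{f_0})^{k-2}=0$. We have $v>0$, and $w_q^{f_0}$ is positive at any prescribed point of $M$ for a suitable $f_0\geq0$. Hence $c=0$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CK} Canuto, B., Kavian, O., Determining coefficients in a class of heat equations via boundary measurements, SIAM J. Math. Anal. 32 (2001), 963--986.

\bibitem{CFKU} C\^arstea, C. I., Feizmohammadi, A., Krupchyk, K., Uhlmann, G., The anisotropic Calder\'on problem and its linearizations from local boundary measurements, arXiv:2612.32591.

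\bibitem{ChK} Choulli, M., Kian, Y., Logarithmic stability in determining the time-dependent zero order coefficient in a parabolic equation from a partial Dirichlet-to-Neumann map. Application to the determination of a nonlinear term, J. Math. Pures Appl. 114 (2018), 235--261.

\bibitem{Es} Escauriaza, L., Carleman inequalities and the heat operator, Duke Math. J. 104 (2000), 113--127.

\bibitem{FKU} Feizmohammadi, A., Kian, Y., Uhlmann, G., Partial data inverse problems for reaction-diffusion and heat equations, arXiv:2406.01387.

\bibitem{FK} Feizmohammadi, A., Krupchyk, K., Complex geometric optics and the local Calder\'on problem, arXiv:2612.48908.

\bibitem{FZ} Fern\'andez-Cara, E., Zuazua, E., The cost of approximate controllability for heat equations: the linear case, Adv. Differential Equations 5 (2000), 465--514.

\bibitem{FLLZ} Fu, S.-R., Li, L., Liu, H., Zhang, Z., Single-point determination of a potential and a nonlinearity in a semilinear biharmonic equation, arXiv:2611.12551.

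\bibitem{FI} Fursikov, A. V., Imanuvilov, O. Yu., Controllability of evolution equations, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{Ho} H\"ormander, L., The analysis of linear partial differential operators I, second edition, Springer, 1990.

\bibitem{Is} Isakov, V., On uniqueness in inverse problems for semilinear parabolic equations, Arch. Rational Mech. Anal. 124 (1993), 1--12.

\bibitem{KLL} Kian, Y., Liimatainen, T., Lin, Y.-H., On determining and breaking the gauge class in inverse problems for reaction-diffusion equations, Forum Math. Sigma 12 (2024), e25.

\bibitem{KiU} Kian, Y., Uhlmann, G., Recovery of nonlinear terms for reaction diffusion equations from boundary measurements, Arch. Rational Mech. Anal. 247 (2023), 6.

\bibitem{KV} Kohn, R., Vogelius, M., Determining conductivity by boundary measurements, Comm. Pure Appl. Math. 37 (1984), 289--298.

\bibitem{KLU} Kurylev, Y., Lassas, M., Uhlmann, G., Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations, Invent. Math. 212 (2018), 781--857.

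\bibitem{Li} Lieberman, G. M., Second order parabolic differential equations, World Scientific, 1996.

\bibitem{OAI} OpenAI, Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{Po} Poon, C.-C., Unique continuation for parabolic equations, Comm. Partial Differential Equations 21 (1996), 521--539.

\bibitem{ST} Salo, M., Tzou, L., Inverse problems for semilinear elliptic PDE with measurements at a single point, Proc. Amer. Math. Soc. 151 (2023), no. 5; arXiv:2202.05290.

\bibitem{SS} Saut, J.-C., Scheurer, B., Unique continuation for some evolution equations, J. Differential Equations 66 (1987), 118--139.

\bibitem{ZDJ} Zheng, Y., Duan, Z., Jing, S., Time-dependent potential recovery from local data on conformally transversally anisotropic manifolds, arXiv:2608.09161.

\bibitem{Zw} Zworski, M., Semiclassical analysis, Graduate Studies in Mathematics 138, American Mathematical Society, 2012.

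\end{thebibliography}
\end{document}
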